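\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Convention}[theorem]{Convention}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\Hf}{\mathcal H}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tb}{\mathbf t}
\newcommand{\Ma}{\mathbf M_\alpha}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator*{\osc}{osc}

\title[The singular set of charged droplets]{On the singular set of minimizers for a model of charged droplets}
\author{Claude}
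\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study minimizers of the energy for charged droplets introduced by Muratov and Novaga. We prove that their singular set has Hausdorff dimension at most $n-1-\eta$, where $\eta>0$ depends only on $n$ and not on the permittivity. We also prove that $\eta$ cannot exceed $1/2$: for any fixed charge, as the permittivity tends to infinity, the singular set of every minimizer has dimension at least $n-\frac32-o(1)$. In particular, singularities occur in $\R^3$ and need not be isolated.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and description of the model}
Surface tension keeps a weakly charged droplet round, whereas strong electric fields are observed to produce conical tips, known as Taylor's cones \cite{Taylor}. The classical energy of a conducting droplet has no minimizers \cite{GNR}. Muratov and Novaga \cite{MN} restored existence by means of the following model.

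Let $n\ge3$, $\beta>1$, $K,Q>0$ and $R\ge1$. For $E\subset\R^n$ set $a_E=\1_{E^c}+\beta\1_E$ and
\[
\G(E)=\min\Big\{\int a_E|\nabla u|^2+K\int\rho^2:\ -\Div(a_E\nabla u)=\rho,\ \rho\1_{E^c}=0,\ \int\rho=1\Big\},
\]
where $u$ ranges over the homogeneous Sobolev space $D^1(\R^n)$. The optimal pair is denoted by $(u_E,\rho_E)$. A droplet with charge $Q$ and permittivity $\beta$ is a solution of
\begin{equation}\label{P}\tag{$\mathcal P_{\beta,K,Q,R}$}
\min\big\{\F(E):=P(E)+Q^2\G(E):\ |E|=|B_1|,\ E\subset B_R\big\}.
\end{equation}
Its \emph{singular set} $\Sigma_E$ is the closed set of points of $\partial E$ having no neighborhood in which $E$ is the subgraph of a $C^1$ function.

De Philippis, Hirsch and Vescovo \cite[Theorem 1.1]{DHV} proved that, if $\beta\le B$, then $\Hf^{n-1-\eta}(\Sigma_E)=0$ for some $\eta=\eta(n,B)>0$. Their $\eta$ comes from the higher integrability theory for equations with measurable coefficients, and it degenerates as $B\to\infty$. The estimates for the related optimal design problem \cite{DF,FJ} depend on the contrast too. Mukoseeva and Vescovo \cite{MV} then obtained higher regularity of the regular part, and showed that for fixed $\beta$ and small $Q$ minimizers are balls. To our knowledge the bound on $\Sigma_E$ has not been improved, and no singular minimizer was known.

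When $\beta$ is close to $1$ one has $\dim_\Hf\Sigma_E\le n-8$, see \cite[Remark 4.6]{DHV}. For large $\beta$, it is asked in \cite{DHV} whether the singularities are Taylor's cones. This would suggest the optimal bound $\dim_\Hf\Sigma_E\le n-3$.

\subsection{Main results}
Our first result removes the dependence on the permittivity.

\begin{theorem}\label{thm:upper}
For every $n\ge3$ there is $\eta=\eta(n)>0$ such that, for all $\beta,K,Q,R$, every minimizer $E$ of \eqref{P} satisfies
\[
\Hf^{n-1-\eta}(\Sigma_E)=0,
\]
and $\partial E\setminus\Sigma_E$ is a $C^{1,\vartheta}$ manifold for all $\vartheta\in(0,1/2)$.
\end{theorem}

The second one shows that the bound $n-3$, and even the bound $n-2$, is false.

\begin{theorem}\label{thm:lower}
Let $n\ge3$, $K,Q>0$, $R>1$ and $D<n-\frac32$. There is $\beta_0$ such that, if $\beta\ge\beta_0$, every minimizer $E$ of \eqref{P} satisfies $\dim_\Hf\Sigma_E\ge D$.
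\end{theorem}

Some comments are in order. Taking the supremum over all parameters and all minimizers, the two theorems give
\[
n-\tfrac32\le\sup\dim_\Hf\Sigma_E<n-1 .
\]
In $\R^3$, therefore, the singular set is in general not even a countable union of points and rectifiable curves. We do not determine the supremum, and our $\eta(n)$ is not explicit. As in \cite{DHV}, the set $\Sigma_E$ may contain points of $\partial B_R$. Theorem \ref{thm:upper} covers them, while Theorem \ref{thm:lower} does not say how much of $\Sigma_E$ lies on $\partial B_R$.

\subsection{Strategy of the proof and structure of the paper}
We regard $\G$ as a minimum over fluxes $\sigma=a_E\nabla u$. A tube of radius $t$ carrying a flux $q$ costs about $t^{n-2}+q^2/(\beta t^{n-1})$ per unit length. The best radius is of order $\tb(q)$, and the resulting cost is proportional to $q^\alpha$, where
\begin{equation}\label{e:t}
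\tb(q):=(q^2/\beta)^{\frac1{2n-3}},\qquad \alpha:=\frac{2n-4}{2n-3}.
\end{equation}
Since $\alpha<1$, the efficient competitors are trees of tubes, as in branched transport \cite{Xia,BCM}.

After some preliminaries in Section \ref{s:min}, we construct such trees in Section \ref{s:trees}. Section \ref{s:balls} uses the mean convexity of $E$ to study the points where $\partial E$ is touched by interior balls. In Section \ref{s:dens} we prove density estimates with an explicit dependence on $\beta$. They imply that most of the perimeter in a ball lies in smaller balls which either have much higher density or are flat from one side. This gives Theorem \ref{thm:upper} in Section \ref{s:upper}.

In Section \ref{s:limit} we show that thin parts of $E$ carrying a large flux converge to optimal transport networks, which are essentially one dimensional. On the other hand the potential is $C^{0,1/2}$, and sets of dimension less than $n-\frac32$ are removable for such harmonic functions \cite{Carleson}. In Section \ref{s:lower} we combine these two facts to build a Cantor subset of $\Sigma_E$. Fractal dimensions in a different branched transport model are studied in \cite{DGR}.

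\section{Local minimality and energy bounds}\label{s:min}

In this section we fix the notation and restate minimality in terms of fluxes. The case $R=1$ is trivial and, for $\beta\le2$, Theorem \ref{thm:upper} is contained in \cite{DHV}. From now on $R>1$, $\beta\ge2$ and $E$ is a minimizer. We set
\[
u=Qu_E,\quad\sigma=a_E\nabla u,\quad \mu(A)=P(E,A),\quad m(A)=\mu(A)+\int_A\frac{|\sigma|^2}{a_E},\quad \eps=\beta^{-\frac1{n-1}},
\]
and we write $N_r(A)$ for the open $r$-neighborhood of $A$. By \cite[Propositions 6.4 and 6.6]{DHV}, $E$ satisfies volume and perimeter density estimates, with constants depending on $\beta$. We may thus take $E$ open, with $\partial E=\spt\mu$. Moreover $\mu(\Sigma_E)=0$.

\begin{Convention}[Universal constants]
A constant is \emph{universal} if it depends only on $n$, and $\lesssim$ denotes an inequality up to such a constant. The letter $\Lambda\ge1$ denotes a constant depending on $n,K,Q,R$ but \emph{not} on $\beta$; it will be enlarged finitely many times. A radius $r$ is \emph{small} if
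\[
\omega(r):=\Lambda r\eps^{2-n}
\]
is below a universal threshold. To \emph{normalize} $B_r(x)$ means to pass to $(E-x)/r$ and $r^{-1/2}u(x+r\,\cdot)$. This multiplies $\mu$ and $m$ by $r^{1-n}$. With $\omega=\omega(r)$, an error $\Lambda r^n$ then becomes $\omega\eps^{n-2}$, and $|\Div\sigma|^2\le\omega^2\eps^{n-2}$.
\end{Convention}

The last bound holds because $0\le u_E,K\rho_E\le\G(E)$ by \cite[Proposition 2.3]{DHV}, and $\G\le C(n,K)$ on sets of volume $|B_1|$ (take $\rho$ constant and use $a_E\ge1$). We also recall from \cite[Proposition 4.4]{DHV} that
\begin{equation}\label{e:Lambda}
\F(E)\le\F(F)+\Lambda|E\Delta F|\quad\text{if }F\subset B_R,\ E\Delta F\subset B_r(x),\ r\le1/\Lambda .
\end{equation}
Here $\Lambda$ is indeed independent of $\beta$. The proof only uses an upper bound for $\F(B_1)$ and the volume adjustment \cite[Proposition 3.6]{DHV}, whose constants depend on $n$ and on a perimeter bound.

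\begin{lemma}\label{l:min}
Let $F$ be as in \eqref{e:Lambda} and let $\sigma'\in L^2(\R^n;\R^n)$ satisfy $\Div\sigma'=\Div\sigma$. Then
\[
P(E)+\int\frac{|\sigma|^2}{a_E}\le P(F)+\int\frac{|\sigma'|^2}{a_F}+\Lambda r^n .
\]
If $F\supset E$, the last term can be replaced by $\Lambda|F\setminus E|$.
\end{lemma}
\begin{proof}
Among fields with a given divergence, $\int|\sigma'|^2/a_F$ is minimized by the one of the form $a_F\nabla v$, $v\in D^1$. So we assume $\sigma'=a_F\nabla v$. If $F\supset E$, then $\rho_E$ is admissible for $F$ and we conclude by \eqref{e:Lambda}.

In general, let $\rho$ be the multiple of $\rho_E\1_{B_r(x)^c}$ with unit mass, and let $\tau$ be the gradient of the Newtonian potential of $Q(\rho-\rho_E)$. Then $\|\rho-\rho_E\|_1$ and $|\int\rho^2-\int\rho_E^2|$ are at most $\Lambda r^n$, and $\int|\tau|^2\le\Lambda r^{n+2}$ by the Sobolev inequality. We expand the square in
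\[
Q^2\G(F)\le\int\frac{|\sigma'+\tau|^2}{a_F}+KQ^2\int\rho^2.
\]
The mixed term is $2Q\int v(\rho-\rho_E)$. Moreover $|v|\le\Lambda$ by Stampacchia's truncation argument, which only needs $a_F\ge1$. Again \eqref{e:Lambda} applies.
\end{proof}

Taking $\sigma'=\sigma$ and using $P(F\cap B_R)\le P(F)$, we recover
\begin{equation}\label{e:out}
P(E)\le P(F)+\Lambda|F\setminus E|\quad\text{if }F\supset E,\ F\setminus E\subset B_{1/\Lambda}(x).
\end{equation}
As in \cite[Proposition 6.4]{DHV}, for $r\le1/\Lambda$ this gives $\mu(B_r(x))\lesssim r^{n-1}$ and, if $x\in\partial E$, also $|B_r(x)\setminus E|\gtrsim r^n$. By the relative isoperimetric inequality,
\begin{equation}\label{e:iso}
|E\cap B_r(x)|\lesssim\mu(B_r(x))^{\frac n{n-1}}\lesssim r\mu(B_r(x))\qquad(x\in\partial E).
\end{equation}

\begin{lemma}\label{l:morrey}
For all $x\in\R^n$ and $r\le1/\Lambda$ we have $m(B_r(x))\lesssim r^{n-1}$.
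\end{lemma}
\begin{proof}
We follow \cite[Lemma 6.5]{DHV}, keeping track of $\beta$. Let $B=B_r(x)$ and $F=E\cup(B\cap B_R)$. Let $\sigma'=a_F\nabla v$ minimize $\int_B|\sigma'|^2/a_F$ among fields with the divergence and normal trace of $\sigma$. By orthogonality and Lemma \ref{l:min},
\begin{equation}\label{e:fill}
\int_B|\sigma|^2\Big(\frac1{a_E}-\frac1{a_F}\Big)+\int_B\frac{|\sigma-\sigma'|^2}{a_F}=\int_B\frac{|\sigma|^2}{a_E}-\int_B\frac{|\sigma'|^2}{a_F}\lesssim r^{n-1}.
\end{equation}
In $B$ we have $a_F=a_{B_R}$, and we claim that for $\lambda\in(0,1)$
\begin{equation}\label{e:twophase}
\int_{B_{\lambda r}(x)}a_F|\nabla v|^2\lesssim(\lambda^n+r^2)\int_Ba_F|\nabla v|^2+\Lambda r^{n+2}.
\end{equation}
Suppose first that $\Div(a_H\nabla h)=0$ in a ball centered on $\partial H$, where $H=\{y_n<0\}$, and put $h^\pm(y)=h(y',\pm y_n)$ for $y_n>0$. Then $h_1=h^++\beta h^-$ and $h_2=h^+-h^-$ extend harmonically by even and odd reflection, and
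\[
(1+\beta)(|\nabla h^+|^2+\beta|\nabla h^-|^2)=|\nabla h_1|^2+\beta|\nabla h_2|^2.
\]
Hence $a_H|\nabla h|^2$ is bounded in the half-size ball by a universal multiple of its average. Together with the estimates for harmonic functions, this gives the decay $\lambda^n$ around any center. To get \eqref{e:twophase}, flatten $\partial B_R$ by a map whose differential is $O(r)$-close to the identity, and compare $v$ with the solution $h$ having the same boundary values. The coefficients change by a relative error $O(r)$, so the constants remain universal.

By \eqref{e:fill} and \eqref{e:twophase}, for a universal $\lambda$ the function $f(r)=r^{1-n}\int_{B_r(x)}|\sigma|^2/a_E$ satisfies $f(\lambda r)\le\frac12f(r)+C$ for $r\le 1/\Lambda$. Since $\int|\sigma|^2/a_E\le\Lambda$, we conclude by iterating and enlarging $\Lambda$.
\end{proof}

\section{Branched competitors}\label{s:trees}

In this section we build trees of tubes and derive two comparison estimates from them. A \emph{network} for a measure $f$ is a pair $(T,\tau)$, where $T=\bigcup_iB_{r_i}(y_i)\subset B_R$ is a countable union of balls, $\tau\in L^2$ vanishes outside $T$, and $\Div\tau=f$. We set
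\[
\cost(T,\tau)=\sum_ir_i^{n-1}+\frac1\beta\int|\tau|^2 .
\]
If all radii are at most $1/\Lambda$, then Lemma \ref{l:morrey} and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:cross}
P(T)+\Lambda|T|+m(T)+\frac1\beta\int|\sigma||\tau|\lesssim\cost(T,\tau).
\end{equation}
The next lemma is a thickened version of the dyadic construction of \cite{Xia}. Functions on a hypersurface are identified with measures through $\Hf^{n-1}$, and $\delta_S$ is the uniform probability on a sphere $S$.

\begin{lemma}\label{l:tree}
Let $r\le2R$ and let $S$ be the intersection of $\overline{B_R}\cap B_r(x)$ with a union of $N$ spheres or hyperplanes. Let $f\in L^2(S)$ have zero integral and put $t=\tb(\|f\|_1)$. Subdivide dyadically a cube of side $4r$ containing $B_r(x)$, and set $b_s=s\sum_I\tb(|f(I)|)^{n-2}$, the sum being over the cubes of side $s$. Then $f$ has a network with $T\subset B_{Cr}(x)$ and
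\[
\cost(T,\tau)\le C\Big(\sum_sb_s^{1/2}\Big)^2+\frac{Ct}\beta\int_Sf^2,\qquad b_s\le Crt^{n-2}(s/r)^{\alpha/2},
\]
where $C=C(n,N)$. In particular the first term is at most $Crt^{n-2}$.
\end{lemma}
\begin{proof}
At most $C(r/s)^{n-1}$ cubes of side $s$ meet $S$. The bound on $b_s$ follows from H\"older's inequality, since $1-(n-1)(1-\alpha)=\alpha/2$.

For each such cube $I$ pick $y\in I\cap S$ and set $z_I=(1-\frac s{8R})y$, so that $B_{s/8}(z_I)\subset B_R$. Let $r_I=\min\{s/16,\tb(|f(I)|)\}$. Let $\nu_I$ be the uniform probability on the ball centered at $z_I$ whose radius is the largest among $r_I$ and the $r_J$, $J$ a child of $I$. If $f(I)\ne0$ and $I'$ is the parent of $I$, we solve $\Div\tau_I=f(I)(\nu_I-\nu_{I'})$ by adding three fields. A radial one contracts $\nu_{I'}$ to the uniform measure on $B_{r_I}(z_{I'})$, an axial one translates this ball to $z_I$, and a radial one expands it to $\nu_I$. Then
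\[
\int|\tau_I|^2\lesssim f(I)^2s\,r_I^{1-n}.
\]
The support of $\tau_I$ is covered by the two balls and by $Cs/r_I$ balls of radius $2r_I$ centered on $[z_I,z_{I'}]$, which lie in $B_R$ by convexity. The union $T$ of all these balls satisfies $\sum r_i^{n-1}\lesssim\sum_sb_s$.

If $r_I=\tb(|f(I)|)$, then $\beta^{-1}\int|\tau_I|^2\lesssim s\,r_I^{n-2}$. Otherwise $s<16t$ and $\int|\tau_I|^2\le Cs\int_{I\cap S}f^2$. The supports of the fields of one generation have bounded overlap. The triangle inequality across generations thus gives the required bound for $\tau=\sum\tau_I$. The partial sums have divergence $\sum_If(I)\nu_I$, with $I$ in the last generation, and this tends weakly to $f$.
\end{proof}

\begin{proposition}\label{p:holder}
For $x,y\in\overline{B_R}$ with $|x-y|\le1/\Lambda$,
\begin{equation}\label{e:holder}
|u(x)-u(y)|^2\lesssim\eps^{n-2}|x-y|.
\end{equation}
If $\dist(y,B_R)>0$ is small, then
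\begin{equation}\label{e:outside}
|\nabla u(y)|^2\lesssim\eps^{n-2}/\dist(y,B_R).
\end{equation}
Consequently \eqref{e:holder} holds in every small ball centered in $\overline{B_R}$.
\end{proposition}
\begin{proof}
Let $S(x,r)=\partial B_{r/2}((1-r/R)x)\subset B_R$. Take $S_1=S(x,r)$ and $S_2=S(y,r')$, with $|x-y|\le r$ and $r'\in\{r,r/2\}$. Define $q$ by $\tb(q)=\eps r$, that is $q^2=\eps^{n-2}r^{2n-3}$, and put $f=q(\delta_{S_1}-\delta_{S_2})$ and $M=\eps^{n-2}r^{n-1}$. Lemma \ref{l:tree} gives a network $(T,\tau)$ for $f$ of cost $\lesssim M$. The Neumann problem in $B_{4r}(x)$ gives a compactly supported $\xi$ with $\Div\xi=f$ and $\int|\xi|^2\lesssim q^2r^{2-n}=M$.

Apply Lemma \ref{l:min} to $F=E\cup T$ and $\sigma'=\sigma\pm(\tau-\xi)$. Since $\int\nabla u\cdot(\tau-\xi)=0$, we get
\[
\Big(1-\frac1\beta\Big)\int_{T\setminus E}\big(|\nabla u|^2\pm2\nabla u\cdot(\tau-\xi)\big)\le P(T)+\Lambda|T|+\int\frac{|\tau-\xi|^2}{a_F}\lesssim M.
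\]
Hence $\int_{T\setminus E}|\nabla u|^2\lesssim M$, and then $|\int_{T\setminus E}\nabla u\cdot\tau|\lesssim M$. On $T\cap E$ we have $\nabla u=\sigma/\beta$ and \eqref{e:cross} applies. Therefore $|\int u\,df|\lesssim M$, so the averages of $u$ on $S_1$ and $S_2$ differ by at most $C(\eps^{n-2}r)^{1/2}$. As $u$ is continuous by De Giorgi's theorem, summing over dyadic radii proves \eqref{e:holder}.

Outside $B_R$ the function $u$ is the Poisson integral of its boundary values. Hence $|\nabla u(y)|^2\lesssim\eps^{n-2}/\dist(y,B_R)+\Lambda$, and \eqref{e:outside} follows.
\end{proof}

We shall use Smirnov's theorem \cite{Smirnov} in the following form. A compactly supported vector measure $j$ whose divergence is a measure can be written as $j=j_0+\int[\gamma]\,d\pi(\gamma)$. Here $\Div j_0=0$, the $\gamma$ are simple oriented arcs, $[\gamma]$ is the tangent measure of $\gamma$, and there is no cancellation:
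\[
|j|=|j_0|+\int|[\gamma]|\,d\pi,\qquad|\Div j|=\int|\Div[\gamma]|\,d\pi .
\]
For a fixed center $x$ we write
\[
A(s)=\Hf^{n-1}(E\cap\partial B_s(x)),\qquad e(s)=\int_{\partial B_s(x)}|\sigma|^2/a_E .
\]

\begin{lemma}\label{l:comp}
Let $x\in\partial E$. For almost every small $r$ there is $t\ge0$ with
\begin{equation}\label{e:tbound}
t\lesssim\big((A(r)+\eps^{n-1}r^{n-1})\,e(r)\big)^{\frac1{2n-3}}+\omega(r)^{\frac1n}\eps r
\end{equation}
such that, for $s=r$ and for almost every $s<r$,
\begin{equation}\label{e:comp}
m(B_s(x))\lesssim A(s)+t^{n-2}s+t\,e(s)+\min\{s\,e(s),\eps^{n-2}s^{n-1}\}+\Lambda s^n .
\end{equation}
\end{lemma}
\begin{proof}
Balls other than $B_R$ are centered at $x$. Let $q=\int_{\partial B_r}|\sigma|+\Lambda r^n$ and $t=\tb(q)$. Then \eqref{e:tbound} follows from the Cauchy--Schwarz inequality.

There is a field $\sigma''$ which vanishes in $B_s$, equals $\sigma$ outside $B_r$, and satisfies
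\[
|\sigma''|\le|\sigma|,\qquad\Div\sigma''=\1_{B_s^c}\Div\sigma+g,
\]
where $g$ is a function on $\partial B_s$ with $|g|\le|\sigma|$ and $\|g\|_1\le q$. This is clear if $s=r$. Otherwise, decompose $\sigma\1_{B_r\setminus B_s}$ by Smirnov's theorem and delete the arcs with both ends on $\partial B_s$.

Write $g=g_1+g_2$ with $g_1=g\1_{\overline{B_R}}$. Put $\kappa=\int g_1$ and fix a sphere $S\subset B_s\cap B_R$ of radius $s/4$. By Lemma \ref{l:tree}, $\kappa\delta_S-g_1$ has a network $(T,\tau)$ of cost $\lesssim t^{n-2}s+t\,e(s)$.

Next, $|\kappa|\le\|g_2\|_1+\Lambda s^n$. Let $p=2(n-1)/n$. By the Sobolev trace inequality, the Neumann problem gives a field $\xi$ vanishing outside $B_s$ with
\[
\Div\xi=\1_{B_s}\Div\sigma-g_2-\kappa\delta_S,\qquad\int|\xi|^2\lesssim\|g_2\|_{L^p(\partial B_s)}^2+\Lambda s^{n}.
\]
H\"older's inequality gives $\|g_2\|_p^2\lesssim s\,e(s)$. Since $p<2$ and $n\ge3$, integrating \eqref{e:outside} gives also $\|g_2\|_p^2\lesssim\eps^{n-2}s^{n-1}$. We conclude by \eqref{e:cross} and Lemma \ref{l:min}, applied to $F=(E\setminus B_s)\cup T$ and $\sigma'=\sigma''+\tau+\xi$. Note that $E\Delta F\subset B_{Cs}$.
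\end{proof}

\section{Interior balls}\label{s:balls}

In this section we exploit \eqref{e:out}. Let $d=\dist(\cdot,E^c)$, let $O_t$ be the union of the open balls of radius $t$ contained in $E$, and set
\[
\Gamma_t=\partial E\cap\overline{O_t}.
\]
The sets $\Gamma_t$ are compact and decrease as $t$ increases. We begin with an estimate of Alexandrov--Bakelman--Pucci type, in the spirit of \cite{Savin}.

\begin{lemma}\label{l:abp}
Let $V\subset\{0<d\le b\}$ be a Borel set. Let $X\subset\partial E$ be a compact set containing the nearest points in $E^c$ of all points of $V$. Then $|V|\le e^{\Lambda b}\,b\,\mu(X)$.
\end{lemma}
\begin{proof}
We first recall a standard consequence of \eqref{e:out}, cf.\ \cite{DV}. If a smooth domain $\{\phi<0\}$ lies locally in $E$ and touches $\partial E$, its mean curvature at the contact point is at least $-\Lambda$. Otherwise we make the contact strict and add to $E$ the small set $W=\{\phi<c\}\setminus E$, $c>0$. The divergence theorem for $\nabla\phi/|\nabla\phi|$ then gives $P(E\cup W)-P(E)<-\Lambda|W|$.

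The function $f(y)=\frac12(|y|^2-d(y)^2)=\sup_{z\notin E}(y\cdot z-\frac12|z|^2)$ is convex. At almost every $y\in V$ it is twice differentiable and $\xi=\nabla f(y)$ is the nearest point. The matrix $D^2f(y)$ vanishes on $\xi-y$; let $\lambda_1,\dots,\lambda_{n-1}\ge0$ be its other eigenvalues. Put $M=D^2f(y)+\delta\,\mathrm{Id}$. If $\xi+w\notin E$ and $w$ is small, testing the supremum defining $f(y+M^{-1}w)$ with $\xi+w$ gives
\[
(\xi-y)\cdot w+\tfrac12w\cdot(\mathrm{Id}-M^{-1})w\ge0 .
\]
The opposite strict inequality thus defines a domain touching $\partial E$ from inside. Letting $\delta\to0$ we find $\sum\lambda_i^{-1}\le n-1+\Lambda b$, and hence $\prod\lambda_i\ge e^{-\Lambda b}$.

For $s\in(0,1)$, the map $y\mapsto sy+(1-s)\nabla f(y)$ is injective. On $V$ its Jacobian is
\[
s\prod(s+(1-s)\lambda_i)\ge s\prod\lambda_i^{1-s}\ge se^{-\Lambda b}.
\]
By the area formula,
\[
e^{-\Lambda b}|V|\le s^{-1}\big|\{0<d\le sb\}\cap N_{2sb}(X)\big|.
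\]
It remains to observe that $s^{-1}\1_{\{0<d\le s\}}dy\rightharpoonup\mu$ as $s\to0$. This holds away from $\Sigma_E$, where $\partial E$ is $C^1$. By \eqref{e:iso} and a covering argument every weak limit is $\lesssim\mu$, so it does not charge $\Sigma_E$.
\end{proof}

\begin{lemma}\label{l:layer}
Let $t$ be small and $w\le1/100$. Let $A\subset\partial E$ be contained in a small ball, with $\dist(x,O_t)\le wt$ for all $x\in A$. Then $A$ is covered by $Ct^{1-n}\mu(N_t(A))$ balls of radius $t$, with $C$ universal, and
\[
\mu\big(N_{wt}(A)\setminus\Gamma_{wt}\big)\lesssim\sqrt w\,\mu(N_t(A)).
\]
\end{lemma}
\begin{proof}
By \eqref{e:iso}, $\mu(B_t(x))\gtrsim t^{n-1}$ for $x\in A$, which gives the first claim. Put $c=(1+2w)t$ and
\[
Z=\{z:d(z)\ge t,\ \dist(z,A)\le2t\},\quad W=\{\dist(\cdot,Z)\le c\},\quad Y=\{\dist(\cdot,Z)=c\}\setminus E .
\]
Then $N_{wt}(A)\subset W$ and $|W|\lesssim t\mu(N_t(A))$.

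Consider the contraction $y\mapsto z+s(y-z)$, where $s\in(0,1)$ and $z$ is any point of $Z$ nearest to $y$. Nearest point projections are monotone, so distances are multiplied by at least $s$. Taking $s=t/c$ we get $|W\cap E|\ge(t/c)^n|W|$, so $|W\setminus E|\lesssim w|W|$. The image $Y_s$ of $Y$ lies in $\{\dist(\cdot,Z)=sc\}$ and satisfies $\Hf^{n-1}(Y_s)\ge s^{n-1}\Hf^{n-1}(Y)$. By the coarea formula, $\Hf^{n-1}(Y)\lesssim|W|/t$. Testing \eqref{e:out} with $E\cup W$ gives
\[
\mu(W)\le\Hf^{n-1}(Y)+Cw\,\mu(N_t(A)).
\]
Now let $V$ be the union of the $Y_s$ with $3wt\le(1-s)c\le\sqrt w\,t$. On $Y_s$ we have $t-sc\le d\le(1-s)c$. Thus $wt\le d\le\sqrt w\,t$ on $V$, and the nearest points of $V$ in $E^c$ lie in $\Gamma_{wt}\cap W$. By Lemma \ref{l:abp} and the coarea formula,
\[
\mu(\Gamma_{wt}\cap W)\ge e^{-\sqrt w}\frac{|V|}{\sqrt w\,t}\ge(1-C\sqrt w)\Hf^{n-1}(Y).
\]
Subtracting the two estimates concludes the proof.
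\end{proof}

The constant in the next lemma depends on $\beta$. This will not affect the exponents.

\begin{lemma}\label{l:crit}
The set $\partial E\setminus\Sigma_E$ is $C^{1,\vartheta}$ for all $\vartheta<1/2$. Moreover there is $c_E>0$ such that
\[
\mu\big(B_r(x)\setminus\Gamma_{r/c_E}\big)\ge c_Er^{n-1}\qquad\text{for all }x\in\Sigma_E,\ r<c_E .
\]
\end{lemma}
\begin{proof}
\emph{Step 1.} Let $x\in\partial E$, and suppose that $|(E\Delta H)\cap B_r(x)|\le\kappa r^n$ for a half-space $H$ with $x\in\partial H$. We claim that $\partial E$ is $C^{1,\vartheta}$ near $x$ if $\kappa$ and $r$ are small enough, depending on $E$ and $\vartheta$.

Given $\lambda$, by \cite[Proposition 6.3(ii) and Lemma 6.5]{DHV} we can ensure $\int_{B_{\lambda r}(x)}|\nabla u_E|^2\le C_E\lambda(\lambda r)^{n-1}$. Choose $s\in(\lambda r/2,\lambda r)$ with $\Hf^{n-1}((E\Delta H)\cap\partial B_s(x))\lesssim\kappa\lambda^{-n}s^{n-1}$. Replacing $E$ by $H$ in $B_s(x)$, \cite[Proposition 4.5]{DHV} gives
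\[
\mu(B_s(x))\le P(H,B_s(x))+C_E(\lambda+\kappa\lambda^{-n}+r)s^{n-1}.
\]
By the divergence theorem, $\int_{B_s(x)}\nu_E\cdot\nu_H\,d\mu\ge P(H,B_s(x))-C\kappa\lambda^{-n}s^{n-1}$. So both the excess and the normalized Dirichlet energy in $B_s(x)$ can be made arbitrarily small, and the $\eps$-regularity theorem \cite[Theorem 1.2]{DHV} applies. This proves the claim, and with it the first assertion.

\emph{Step 2.} Suppose that the second assertion fails with constant $1/k$ in $B_{r_k}(x_k)$. Up to a subsequence, $(E-x_k)/r_k\to F$ in $L^1_{\rm loc}$. By the density estimates, $0\in\partial F$ and every point of $\partial F\cap B_1$ is a limit of points touched by interior balls of radius $k$. It therefore lies on the boundary of a half-space contained in $F$. Since $B_1\setminus F$ has interior points, it is convex.

Hence removing a subset of $B_1$ from $F$ does not decrease the perimeter. By \eqref{e:out}, neither does adding one. So $F$ minimizes the perimeter in $B_1$. Its tangent cone at $0$ contains a half-space, and is therefore a half-space \cite[Theorem 15.5]{Giusti84}. By Step 1, $x_k\notin\Sigma_E$ for large $k$, a contradiction.
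\end{proof}

\section{Density estimates}\label{s:dens}

In this section we compare $E\cap B_r(x)$, for $x\in\partial E$, with a tube whose radius $\ell=\ell(x,r)$ is defined by
\[
\ell^{n-2}r=\mu(B_r(x))+\eps^{n-2}r^{n-1}.
\]
Note that $\eps r\le\ell\lesssim r$.

\subsection{Upper bounds}

\begin{proposition}\label{p:mono}
Let $x\in\partial E$, let $r$ be small and $\ell=\ell(x,r)$. Then
\begin{gather}
m(B_s(x))\lesssim\ell^{n-2}s\qquad\text{for all }s\le r/2,\label{e:mono}\\
\ell\gtrsim\min\{t,r\}\qquad\text{if }x\in\Gamma_t,\label{e:thick}\\
|E\cap B_{r/8}(x)|\lesssim t\,\mu(B_r(x))+\ell\,\mu(\Gamma_t\cap B_r(x))\qquad\text{for all }t>0.\label{e:vol}
\end{gather}
In particular $|E\cap B_{r/8}(x)|\lesssim\ell\,\mu(B_r(x))\le\ell^{n-1}r$.
\end{proposition}
\begin{proof}
Normalize $B_r(x)$. By Lemma \ref{l:morrey}, in proving \eqref{e:mono} we may assume that $\ell$ is below any given universal constant.

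\emph{Step 1.} Let $\frac12\le s_1<s_2\le1$, $h=s_2-s_1$ and $M=m(B_{s_2})\lesssim1$. We claim that
\begin{equation}\label{e:absorb}
m(B_{s_1})\le\tfrac12M+Ch^{-8n}\ell^{n-2}.
\end{equation}
This is trivial if $h<\ell^{1/8}$. Otherwise choose $s\in(s_1,s_2)$ such that $e(s)\lesssim M/h$, $A(s)\lesssim|E\cap B_1|/h$, and the perimeter of $E\cap\partial B_s$ in the sphere is $\lesssim\ell^{n-2}/h$. By \eqref{e:iso}, $A(s)\ll1$, so the isoperimetric inequality on the sphere gives $A(s)\lesssim h^{-2}\ell^{n-1}$. Apply Lemma \ref{l:comp} with both radii equal to $s$. Then
\[
t\lesssim(h^{-3}\ell^{n-1}M)^{\frac1{2n-3}}+\ell .
\]
It follows that $t\,e(s)\lesssim\ell^{1/4}M$. By Young's inequality, $t^{n-2}\le\delta M+C_\delta h^{-3}\ell^{n-2}$ for every $\delta>0$. This proves \eqref{e:absorb}. The iteration lemma \cite[Lemma 6.1]{Giusti03} now yields $m(B_{1/2})\lesssim\ell^{n-2}$.

\emph{Step 2.} By Step 1 we can fix the outer radius in Lemma \ref{l:comp} in $(\frac14,\frac12)$ so that $t\lesssim\ell$. Let $f(s)=s^{1-n}m(B_s)$. For $s\le\frac14$, choosing the inner radius in $(s/2,s)$ by averaging and using \eqref{e:iso}, we obtain
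\[
f(s/2)\lesssim f(s)^{\frac n{n-1}}+(\ell/s)f(s)+(\ell/s)^{n-2}.
\]
Choose first $C_1$ and then $C_2$ large and universal. By induction, $f(s)\le C_1(\ell/s)^{n-2}$ for all dyadic $s\in[C_2\ell,\frac14]$. For $s\lesssim\ell$ we use Lemma \ref{l:morrey}. This proves \eqref{e:mono}.

\emph{Step 3.} If $x\in\Gamma_t$ and $s=\min\{t,\frac12\}$, then $\mu(B_s)\gtrsim s^{n-1}$ by \eqref{e:iso}. Hence \eqref{e:mono} gives \eqref{e:thick}. A nearest point $z$ of $y\in E\cap B_{1/8}$ lies in $\Gamma_{d(y)}\cap B_{1/4}$, so that $d(y)\lesssim\ell(z,\frac12)\lesssim\ell$. Applying Lemma \ref{l:abp} to $B_{1/8}\cap\{0<d<t\}$ and to $B_{1/8}\cap\{d\ge t\}$ proves \eqref{e:vol}.
\end{proof}

\subsection{Lower bounds}
We first show that a set of volume much less than $r^n/\beta$ hardly affects the field.

\begin{lemma}\label{l:harm}
For every $\delta\in(0,1)$ there is $\delta'=\delta'(n,\delta)>0$ with the following property. If $x\in\partial E$, $\omega(r)\le\delta'$ and $\beta|E\cap B_r(x)|\le\delta'r^n$, then for all $\lambda\le1/4$
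\[
\mu(B_{r/2}(x))\lesssim\delta\,m(B_r(x))+\Lambda r^n,\qquad m(B_{\lambda r}(x))\lesssim(\lambda^n+\delta)\,m(B_r(x))+\Lambda r^n .
\]
\end{lemma}
\begin{proof}
Normalize $B_r(x)$ and let $M=m(B_1)+\omega\eps^{n-2}\lesssim1$, so that $|\Div\sigma|^2\le\delta'M$. As above, choose $s\in(\frac12,\frac34)$ with $e(s)\lesssim M$, $\beta A(s)\lesssim\delta'$ and $A(s)\lesssim M^{\frac{n-1}{n-2}}$. Split the normal trace of $\sigma$ on $\partial B_s$ as $g_1+g_2$, where $g_1$ is its restriction to $E$, and put $t=\tb(\|g_1\|_1)$. Then
\[
\|g_1\|_1^2\lesssim\delta'M,\quad\|g_2\|_2^2\lesssim M,\quad t^{n-2}\lesssim M,\quad t^{2n-3}\lesssim\delta',\quad A(s)\lesssim\delta'^{\frac1{n-1}}M .
\]

Fix a grid of small side $\zeta$. For each cube $I$ meeting $E\cap\partial B_s$, take a sphere $S_I$ of radius $\zeta$ in the container, within distance $C\zeta$ of $I$. Apply Lemma \ref{l:tree} at scale $C\zeta$ to each $g_1(I)\delta_{S_I}-g_1\1_I$. By bounded overlap and H\"older's inequality, the sum of these networks is a network $(T,\tau)$ of cost $\lesssim(\zeta^{\alpha/2}+t)M$.

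Let $h$ be the harmonic function in $B_s$ with $h(0)=0$ and $\partial_\nu h=g_2-\bar g_2$. The mean value $\bar g_2$ satisfies $\bar g_2^2\lesssim\delta'M$. Hence there is a field $\xi$ vanishing outside $B_1$ with
\[
\Div\xi=\1_{B_s}\Div\sigma-\bar g_2\,\Hf^{n-1}|_{\partial B_s}-\sum_Ig_1(I)\delta_{S_I},\qquad\int|\xi|^2\le C(\zeta)\delta'M .
\]
Apply Lemma \ref{l:min} to $(E\setminus B_s)\cup T$ and $\sigma\1_{B_s^c}+\nabla h\1_{B_s}+\tau+\xi$. If first $\zeta$ and then $\delta'$ are small enough, we get
\begin{equation}\label{e:harm}
m(B_s)\le\int_{B_s}|\nabla h|^2+\delta M+C\omega\eps^{n-2}.
\end{equation}

Let $\tilde h(y)=h((1-\zeta)y)$. An expansion in spherical harmonics gives $\int_{B_s}|\nabla(h-\tilde h)|^2\lesssim\zeta M$, while $\|\tilde h\|_{C^1(B_s)}^2\le C(\zeta)M$. Since $\int_{E\cap B_1}|\sigma|\le(\delta'M)^{1/2}$, an integration by parts gives
\[
\Big|\int_{B_s}\frac{\sigma\cdot\nabla\tilde h}{a_E}-\int_{B_s}\nabla h\cdot\nabla\tilde h\Big|\le C(\zeta)\sqrt{\delta'}M .
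\]
Together with \eqref{e:harm} and $a_E\ge1$, this yields
\[
\mu(B_s)+\int_{B_s}\frac{|\sigma-\nabla\tilde h|^2}{a_E}\lesssim\delta M+\omega\eps^{n-2}.
\]
Both claims follow, because $|\nabla\tilde h|^2\lesssim M$ in $B_{1/4}$.
\end{proof}

\begin{proposition}\label{p:lower}
For $x\in\partial E$ and $r$ small, $\mu(B_r(x))\gtrsim\eps^{n-2}r^{n-1}$. Hence $\mu(B_r(x))$ is comparable to $\ell(x,r)^{n-2}r$.
\end{proposition}
\begin{proof}
Let $p(r)\le f(r)$ be $\mu(B_r(x))$ and $m(B_r(x))$ divided by $\eps^{n-2}r^{n-1}$. If $p(r)\le1$, then $\ell\lesssim\eps r$. Proposition \ref{p:mono} then gives $f(r/8)\lesssim1$ and $\beta|E\cap B_{r/8}(x)|\lesssim p(r)r^n$. By Lemma \ref{l:harm}, for each $\lambda\le1/32$ there is $c(\lambda)>0$ such that
\[
p(r),\omega(r)\le c(\lambda)\quad\Longrightarrow\quad f(\lambda r)\le C\lambda\min\{1,f(r)\}+C(\lambda)\omega(r),
\]
with $C$ universal. Fix $\lambda_0$ with $C\lambda_0\le\frac12$, and then $\lambda_1$ with $C\lambda_1\le c(\lambda_0)/2$. If $r$ is small and $p(r)\le c(\lambda_1)$, then $f(\lambda_1r)\le c(\lambda_0)$. We can thus iterate the implication with $\lambda_0$, obtaining $f(\lambda_0^k\lambda_1r)\to0$. This contradicts the ($\beta$-dependent) lower density estimate of \cite{DHV}.
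\end{proof}

\begin{proposition}\label{p:nondeg}
For every $\delta>0$ there is $\delta'=\delta'(n,\delta)>0$ such that the following holds for $x\in\partial E$, $\omega(r)\le\delta'$ and $\ell=\ell(x,r)$. We have $\mu(B_{r/32}(x))\le\delta\mu(B_r(x))$ in each of the cases
\begin{enumerate}
\item[(i)] $|E\cap B_{r/8}(x)|\le\delta'\ell^{n-1}r$;
\item[(ii)] $\ell\le\delta'r$ and $\beta\ell\,(\osc_{B_r(x)}u)^2\le\delta'r^2$.
\end{enumerate}
Without these assumptions, for every $t>0$ we have
\begin{equation}\label{e:nd}
\mu(B_{r/32}(x))\le\delta\mu(B_r(x))+C(n,\delta)\big(\mu(\Gamma_t\cap B_r(x))+t^{n-2}r\big).
\end{equation}
\end{proposition}
\begin{proof}
Normalize $B_r(x)$ and recall that $m(B_{1/2})\lesssim\ell^{n-2}\lesssim\mu(B_1)$.

Assume (i) and $\ell\ge M\eps$. Choose $s\in(\frac1{16},\frac18)$ with $A(s)\lesssim\delta'\ell^{n-1}$ and $e(s)\lesssim\ell^{n-2}$, and apply Lemma \ref{l:comp} with both radii equal to $s$. By \eqref{e:tbound}, $t/\ell$ is arbitrarily small if $M$ is large and $\delta'$ is small. The same is then true of the right-hand side of \eqref{e:comp} divided by $\ell^{n-2}$. This fixes $M=M(n,\delta)$. If instead $\ell\le M\eps$, then $\beta|E\cap B_{1/8}|\le\delta'M^{n-1}$ and we apply Lemma \ref{l:harm}.

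Assume (ii). Since $\int_{B_{1/8}}a_E\lesssim\beta\ell^{n-1}$, Caccioppoli's inequality gives $\int_{B_{1/16}}a_E|\nabla u|^2\lesssim\delta'\ell^{n-2}$. We choose $s\in(\frac1{32},\frac1{16})$ with $A(s)\lesssim\ell^{n-1}\le\delta'\ell^{n-2}$ and $e(s)\lesssim\delta'\ell^{n-2}$, and conclude again by Lemma \ref{l:comp}.

Finally, if (i) fails, then \eqref{e:vol} shows that either $\delta'\ell\lesssim t$ or $\delta'\mu(B_1)\lesssim\mu(\Gamma_t\cap B_1)$. This gives \eqref{e:nd}.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{s:upper}

In this section we prove a covering estimate for the quantity
\[
\Phi(x,r)=r^{n-1-\eta}\theta(x,r)^\gamma,\qquad\text{where }\theta(x,r)=r^{1-n}\mu(B_{2r}(x)),
\]
and $\eta,1-\gamma\in(0,\frac1{100})$ are to be chosen. In the two lemmas below a small ball centered on $\partial E$ has been normalized, and $p=\mu(B_2)\lesssim1$. When we cover a set by balls of equal radius, the centers form a maximal separated subset of it, so that the doubled balls have bounded overlap. For any family of balls, H\"older's inequality gives
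\begin{equation}\label{e:H}
\sum_ir_i^{n-1}\theta(x_i,r_i)^\gamma\le\Big(\sum_i\mu(B_{2r_i}(x_i))\Big)^\gamma\Big(\sum_ir_i^{n-1}\Big)^{1-\gamma}.
\end{equation}

\begin{lemma}\label{l:most}
Let $\delta,w\in(0,1)$, and let $\lambda$ and $\omega$ be small enough in terms of $n,\delta,w$. With $\ell=p^{1/(n-2)}$, there is $t\in[\lambda^{1/2}\ell,\lambda^{1/4}\ell]$ such that
\[
Z=\big\{y\in\partial E\cap B_{3/2}:\dist(y,\Gamma_t)>\tfrac12\max\{\lambda,wt\}\big\}\quad\text{satisfies}\quad\mu(Z)\lesssim\delta p .
\]
\end{lemma}
\begin{proof}
Let $L=\log(1/\lambda)$, fix $t$ in the given range, and put $\varrho(y)=\frac14\min\{\dist(y,\Gamma_t),\frac14\}$. Since $\varrho$ is $\frac14$-Lipschitz, there are points $y_i\in Z$ such that, with $\varrho_i=\varrho(y_i)$, the balls $B_{\varrho_i/32}(y_i)$ cover $Z$ and the balls $B_{\varrho_i}(y_i)\subset B_2\setminus\Gamma_t$ have bounded overlap. Summing \eqref{e:nd}, with $t/L^2$ in place of $t$, we get
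\begin{equation}\label{e:sum}
\mu(Z)\lesssim\delta p+C_\delta\,\mu\big(B_2\cap\Gamma_{t/L^2}\setminus\Gamma_t\big)+C_\delta(t/L^2)^{n-2}\sum_i\varrho_i .
\end{equation}
There are boundedly many $i$ with $\varrho_i=\frac1{16}$, and $t^{n-2}\le p$. For every other $i$ there is $z_i\in\Gamma_t$ at distance $4\varrho_i$ from $y_i$. By \eqref{e:thick} and Proposition \ref{p:lower},
\[
\mu(B_{\varrho_i}(z_i))\gtrsim\min\{t,\varrho_i\}^{n-2}\varrho_i\gtrsim(wt)^{n-2}\varrho_i .
\]
These balls lie in $B_2$. Those with radius in a given dyadic range have bounded overlap, and there are $O(L)$ ranges. So the last term in \eqref{e:sum} is at most $C_\delta w^{2-n}p/L$.

The sets $\Gamma_{t/L^2}\setminus\Gamma_t$ with $t=\lambda^{1/4}\ell L^{-2j}$ are disjoint, and at least $cL/\log L$ of these values of $t$ are allowed. For one of them the middle term in \eqref{e:sum} is at most $C_\delta\,p\log L/L$.
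\end{proof}

\begin{lemma}\label{l:flat}
Let $w\le1/100$ and $t\le1/2$. Let $A\subset\Sigma_E\cap B_1$ satisfy $\dist(x,O_t)\le wt$ for all $x\in A$. Then $A$ is covered by finitely many balls $B_{r_i}(x_i)$, with $x_i\in A$ and $r_i\le t$, such that $\sum\Phi(x_i,r_i)\lesssim t^{-\eta}w^{1/4}p$.
\end{lemma}
\begin{proof}
Set $w_j=w^{2^j}$, $t_0=t$ and $t_{j+1}=w_jt_j$, so that $t_{j+2}=w_j^3t_j\ge w_j^4t$. Let $A_0=A$ and
\[
A_{j+1}=\{x\in A_j:\dist(x,O_{t_{j+1}})\le t_{j+2}\}.
\]
By Lemma \ref{l:layer}, $A_j$ is covered by $Ct_j^{1-n}p$ balls of radius $t_j$, and
\begin{equation}\label{e:layerj}
\mu\big(N_{t_{j+1}}(A_j)\setminus\Gamma_{t_{j+1}}\big)\lesssim w_j^{1/2}p .
\end{equation}
Cover $A_j\setminus A_{j+1}$ by balls of radius $t_{j+2}/2$. Then $\sum r_i^{n-1}\lesssim w_j^{-3}p$, and the doubled balls lie in the set appearing in \eqref{e:layerj}. By \eqref{e:H} these balls contribute at most
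\[
Ct^{-\eta}w_j^{\gamma/2-3(1-\gamma)-4\eta}p\le Ct^{-\eta}w_j^{1/4}p .
\]
We do this for all $j<J$, and we cover $A_J$ by balls of radius $t_{J+2}$. If $J$ is large, Lemma \ref{l:crit} and \eqref{e:layerj} show that the latter satisfy $c_E\sum r_i^{n-1}\lesssim w_J^{1/2}p$. Since $\theta\lesssim1$, they contribute at most $Cc_E^{-1}t^{-\eta}w_J^{1/2-4\eta}p$, which tends to $0$ as $J\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We claim that there are universal $\eta,\gamma$ with the following property. For $x\in\Sigma_E$ and $r$ small, $\Sigma_E\cap B_r(x)$ is covered by finitely many balls $B_{r_i}(x_i)$, with $x_i\in\Sigma_E$ and $r_i\le r/2$, such that
\begin{equation}\label{e:step}
\sum_i\Phi(x_i,r_i)\le\tfrac12\Phi(x,r).
\end{equation}
Since $\theta\gtrsim\eps^{n-2}$ on $\partial E$, iterating \eqref{e:step} gives $\Hf^{n-1-\eta}(\Sigma_E)=0$. In view of Lemma \ref{l:crit}, this proves the theorem.

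Normalize $B_r(x)$, so that $\Phi(x,r)$ becomes $p^\gamma$, and take $t$ from Lemma \ref{l:most}. Let $A$ be the set of $y\in\Sigma_E\cap B_1$ with $\dist(y,\Gamma_t)\le\max\{\lambda,wt\}$. Cover the rest of $\Sigma_E\cap B_1$ by balls of radius $\lambda/4$. The doubled balls meet $\partial E$ only in $Z$, so by \eqref{e:H} they contribute at most $C\lambda^{-\eta}(\delta p)^\gamma\lambda^{\gamma-1}$. To cover $A$ we distinguish two cases.

\emph{Case 1: $wt\le\lambda$.} Cover $A$ by balls of radius $\lambda$. Each doubled ball contains a ball of radius $\lambda$ centered on $\Gamma_t$. By \eqref{e:thick} and Proposition \ref{p:lower}, if $\lambda$ is small in terms of $w$,
\[
\theta(x_i,\lambda)\gtrsim(wt/\lambda)^{n-2}\ge(w\lambda^{-1/2})^{n-2}p\ge\lambda^{-1/4}p .
\]
Since $\sum\lambda^{n-1}\theta(x_i,\lambda)\lesssim p$, these balls contribute at most $C\lambda^{-\eta}\lambda^{(1-\gamma)/4}p^\gamma$.

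\emph{Case 2: $wt>\lambda$.} Lemma \ref{l:flat} covers $A$ with a contribution of at most $C\lambda^{-\eta}w^{1/4}p^\gamma$.

Altogether, with $\kappa=\lambda^{1-\gamma}$ and $C$ universal,
\[
\sum_i\Phi(x_i,r_i)\le C\lambda^{-\eta}\big(\delta^{1/2}\kappa^{-1}+\kappa^{1/4}+w^{1/4}\big)p^\gamma .
\]
Choose $\kappa$ and $w$, and then $\delta$, so that the bracket is at most $1/(4C)$. Then fix $\lambda$ sufficiently small, and define $\gamma$ and $\eta$ by $\lambda^{1-\gamma}=\kappa$ and $\lambda^{-\eta}=2$. All these choices are universal, and \eqref{e:step} follows.
\end{proof}

\section{The branched transport limit}\label{s:limit}

In this section we describe minimizers in balls where $\eps r\ll\ell\ll r$. We identify one dimensional currents of finite mass with vector measures. If $j$ is rectifiable with multiplicity $q\ge0$, we set $\Ma(j)=\int q^\alpha\,d\Hf^1$. We call $j$ \emph{optimal} if $\Ma(j)$ is finite and minimal among compactly supported rectifiable currents of finite mass with the same divergence. We need two known results.
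\begin{itemize}
\item A normal current whose slices by almost all coordinate hyperplanes are purely atomic is rectifiable \cite{White}.
\item If $j$ is rectifiable with finite mass and $\Div j$ is a finite sum of atoms, then for every $\delta>0$ there is a polyhedral $G$ with $\Div G=\Div j$ and $\Ma(G)\le\Ma(j)+\delta$ \cite[Corollary 1.3]{CFM}.
\end{itemize}
The slicing argument below is of the kind used for phase field approximations of $\Ma$, cf.\ \cite{OS}.

\begin{proposition}\label{p:limit}
Let $E_k$ be minimizers, with arbitrary parameters, normalized in balls centered on $\partial E_k$ with $\omega_k\to0$. Let $\ell_k^{n-2}=\mu_k(B_2)$, and assume that $\ell_k\to0$ and $\ell_k/\eps_k\to\infty$. Then there are $s\in(\frac32,\frac74)$ and an optimal current in $\overline{B_s}$, whose divergence is an atomic measure on $\partial B_s$, such that along a subsequence
\[
\ell_k^{2-n}m_k\rightharpoonup c_*q^\alpha\Hf^1\qquad\text{in }B_s .
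\]
Here $q$ is the multiplicity of the current and $c_*>0$ is universal.
\end{proposition}
\begin{proof}
We pass to subsequences freely.

\emph{Step 1: compactness.} With $j_k=(\beta_k\ell_k^{2n-3})^{-1/2}\sigma_k$ we have
\[
\ell_k^{2-n}m_k=\ell_k^{2-n}\mu_k+\ell_k^{n-1}\big(\1_{E_k}+\beta_k\1_{E_k^c}\big)|j_k|^2dy .
\]
On compact subsets of $B_2$ these measures are bounded and $E_k$ has volume $O(\ell_k^{n-1})$. Near $\partial E_k$ this is Proposition \ref{p:mono}. Balls of fixed size away from $\partial E_k$ lie outside $E_k$ by \eqref{e:iso}; there $u_k$ is harmonic and \eqref{e:holder} applies. Since $\beta_k\ell_k^{n-1}\to\infty$, it follows that $j_k\1_{E_k^c}\to0$ in $L^2_{\rm loc}$ and that $j_k$ is bounded in $L^1_{\rm loc}$. Moreover $\Div j_k\to0$ uniformly. So in $B_2$ we have $j_k\rightharpoonup j$ with $\Div j=0$, and $\ell_k^{2-n}m_k\rightharpoonup m_\infty$.

\emph{Step 2: lower bound.} Let $c_*=\min_{a>0}(c_na^{\frac{n-2}{n-1}}+a^{-1})$, where $c_n$ is the isoperimetric constant of $\R^{n-1}$. For a bounded set $W\subset\R^{n-1}$ and $f\in L^2(W)$, the isoperimetric and Cauchy--Schwarz inequalities give
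\begin{equation}\label{e:slice}
\ell_k^{2-n}P(W)+\ell_k^{n-1}\int_Wf^2\ge c_*\Big(\int_W|f|\Big)^\alpha .
\end{equation}
For a prescribed integral, equality holds when $f$ is constant and $W$ is a suitable disc, of radius proportional to $\ell_k$.

Fix a unit vector $v$ and an open set $U\Subset B_2$, and let $H_c=\{y\cdot v=c\}$. For $\varphi\in C^1_c(U)$ the functions $c\mapsto\int_{H_c}\varphi\,j_k\cdot v$ are bounded in $BV(\R)$. Hence, for almost every $c$ and all $\varphi$ in a countable dense family, they converge to $\int\varphi\,dj^c$, where $j^c$ is the slice of $j$. We may also assume that $\Hf^{n-1}(E_k\cap U\cap H_c)=o(\ell_k^{n-2})$ for almost every $c$.

Let $\nu_k^c$ be the measure on $U\cap H_c$ given by $\ell_k^{2-n}$ times the sum of the perimeter of $E_k\cap H_c$ and of $|\sigma_k|^2/a_{E_k}$. By the coarea formula and Fatou's lemma,
\[
\int\liminf_k\nu_k^c(U)\,dc\le m_\infty(\overline U).
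\]
Fix a generic $c$, and let $\nu^c$ be a weak limit along a subsequence realizing the lower limit. Take $\varphi$ in the dense family with $|\varphi|\le1$. By averaging, we can cut $E_k\cap H_c$ inside any given neighborhood of $\spt\varphi$, keeping its part in $\spt\varphi$ and creating perimeter $o(\ell_k^{n-2})$. The flux outside $E_k$ tends to zero. So \eqref{e:slice} gives $c_*|\int\varphi\,dj^c|^\alpha\le\nu^c(\spt\varphi)$.

It follows that $c_*|j^c|(W)^\alpha\le\nu^c(W)$ for all Borel $W\subset U$. Since $\alpha<1$, the measure $j^c$ is purely atomic in $U$, and $c_*\sum_{y\in U}|j^c(\{y\})|^\alpha\le\nu^c(U)$. Thus $j$ is rectifiable, say with multiplicity $q$ and unit tangent $\vec\jmath$. Integrating in $c$ we find $c_*\int_Uq^\alpha|\vec\jmath\cdot v|\,d\Hf^1\le m_\infty(\overline U)$. As $U$ and $v$ are arbitrary,
\begin{equation}\label{e:liminf}
m_\infty\ge c_*q^\alpha\Hf^1 .
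\end{equation}

\emph{Step 3: upper bound.} By Fatou's lemma and slicing, choose $s\in(\frac32,\frac74)$ such that the following hold.
\begin{itemize}
\item $A_k(s)=O(\ell_k^{n-1})$ and $e_k(s)=O(\ell_k^{n-2})$.
\item The normal traces $g_k$ of $j_k$ on $\partial B_s$ converge weakly to $g=-\Div(j\1_{B_s})$.
\item $g$ is atomic, with $\sum_y|g(\{y\})|^\alpha<\infty$.
\end{itemize}
Let $j'$ be any competitor with $\Div j'=-g$. We claim that
\begin{equation}\label{e:limsup}
m_\infty(B_s)\le c_*\Ma(j').
\end{equation}
Together with \eqref{e:liminf}, this proves the proposition for the current $j\1_{B_s}$.

Fix $\delta>0$. Join all but finitely many atoms of $g$ to the first one by segments, and apply the polyhedral approximation. We obtain a polyhedral $G$ with $\Ma(G)\le\Ma(j')+\delta$, such that $g+\Div G$ is supported on $\partial B_s$ and has total variation at most $\delta$. By projection we may assume that $G$ lies in the convex hull of $\spt\Div G$. It then lies in $\overline{B_s}$ and in the limit of the rescaled containers, which is a closed half-space or $\R^n$.

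Replace each edge of $G$ by a cylinder with a constant axial field carrying the same flux, chosen to give equality in \eqref{e:slice}. After a translation by $o(1)$, the union $T_k'$ of the cylinders lies in the $k$-th container. Let $J_k$ be the sum of the fields. The cylinders overlap, or leave $B_s$, only within distance $o(1)$ of the vertices. Hence
\[
\ell_k^{2-n}P(T_k')+\ell_k^{n-1}\int|J_k|^2\le c_*\Ma(G)+o(1),\qquad\ell_k^{n-1}\int_{B_s^c}|J_k|^2\to0 .
\]

We now correct the divergence as in Lemma \ref{l:comp}. The part of $g_k$ outside the container is moved to a sphere $S$ by a field $\xi_k$, which in the units of $\sigma_k$ has energy $O(\eps_k^{n-2})=o(\ell_k^{n-2})$. Let $g_{k,1}$ be the remaining part of $g_k$, and let $\kappa_k\to0$ be its integral. What is left to correct is
\[
f_k=g_{k,1}-\kappa_k\delta_S+\Div J_k\ \rightharpoonup\ g+\Div G .
\]
This measure lives on a fixed number of spheres and hyperplanes, and $\|f_k\|_1+\ell_k^{n-1}\|f_k\|_2^2$ is bounded. Apply Lemma \ref{l:tree} to $-(\beta_k\ell_k^{2n-3})^{1/2}f_k$, using a grid whose faces are not charged by the weak limit of $|f_k|$. The second term of the cost is $o(\ell_k^{n-2})$. For each dyadic side $\zeta$,
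\[
\ell_k^{2-n}b_\zeta=\zeta\sum_I|f_k(I)|^\alpha\to\zeta\sum_I|(g+\Div G)(I)|^\alpha\lesssim\zeta^{\alpha/2}\delta^\alpha,
\]
and the left-hand side is at most $C_G\zeta^{\alpha/2}$. The proof of Lemma \ref{l:tree} shows that the constant in front of $(\sum b_\zeta^{1/2})^2$ does not depend on $N$. By dominated convergence, the networks $(T_k,\tau_k)$ satisfy $\limsup\ell_k^{2-n}\cost(T_k,\tau_k)\lesssim\delta^\alpha$.

Finally, apply Lemma \ref{l:min} to the set $(E_k\setminus B_s)\cup T_k'\cup T_k$ and to the field
\[
\sigma_k\1_{B_s^c}+(\beta_k\ell_k^{2n-3})^{1/2}J_k+\tau_k+\xi_k.
\]
We bound the mixed terms by \eqref{e:cross} and the Cauchy--Schwarz inequality. Letting $k\to\infty$ and then $\delta\to0$ proves \eqref{e:limsup}.
\end{proof}

The limit may have infinitely many sources and sinks, with intersecting supports, so we prove directly the regularity property that we need. Step 1 below is the usual concavity argument for the single path and no loop properties, cf.\ \cite{BCM}.

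\begin{lemma}\label{l:net}
Let $j$ be an optimal current as in Proposition \ref{p:limit}. There is $C$, depending on $j$, such that for all small $\delta>0$ there is a compact set $F$ with
\[
\int_{B_{5/4}\setminus F}q^\alpha\,d\Hf^1\le C\delta^\alpha,
\]
which for each $\varrho\le1$ is covered by $L/\varrho$ balls of radius $\varrho$, where $L=C\delta^{\alpha-1}|\log\delta|^{2n}$.
\end{lemma}
\begin{proof}
In this proof constants may depend on $j$.

\emph{Step 1.} In Smirnov's decomposition of $j$ we have $j_0=0$, since otherwise removing $j_0$ would decrease $\Ma$. The arcs fall into countably many classes, according to their pair of endpoints. Let $j_1,j_2$ be the averages of $[\gamma]$ over two subsets of positive measure of one class. For small $|z|$, the current $j+z(j_1-j_2)$ is a competitor with the same orientation as $j$, and its multiplicity is affine in $z$. Strict concavity forces $j_1=j_2$. So each class of positive measure reduces to a single arc, and
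\[
j=\sum_i\pi_i[\gamma_i],\qquad q=\sum_i\pi_i\1_{\gamma_i},\qquad\pi_i>0 .
\]
No finite union of the $\gamma_i$ contains a simple closed curve. Indeed, $q$ would be bounded below on it, and adding small multiples of the curve would again contradict strict concavity.

\emph{Step 2.} Take $r\in[1,s]$ and a family of arcs of total weight $w$. From each of them remove the part between its first and last point on $\partial B_r$, and let $q'$ be the removed multiplicity. Restore the divergence by the tree of Lemma \ref{l:tree}, with segments in place of tubes. Optimality gives
\begin{equation}\label{e:reroute}
\int\big(q^\alpha-(q-q')^\alpha\big)\,d\Hf^1\le Cw^\alpha .
\end{equation}
Call an arc \emph{long} if its length exceeds $\delta^{\alpha-1}$, and \emph{short} otherwise. Since $q$ is bounded, the integrand in \eqref{e:reroute} is at least $q'/C$. For the family of long arcs and $r=s$ we get $\delta^{\alpha-1}w\le Cw^\alpha$. So the long arcs have total weight at most $C\delta$.

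For a compact set $F$, let $w(F,r)$ be the total weight of the short arcs meeting $B_r\setminus F$. Applying \eqref{e:reroute} to these and to the long arcs, we obtain
\begin{equation}\label{e:rest}
\int_{B_r\setminus F}q^\alpha\,d\Hf^1\le C\big(w(F,r)+\delta\big)^\alpha .
\end{equation}

\emph{Step 3.} Call a finite union $F$ of short arcs \emph{saturated} if no short arc meets two of its components. Any finite union becomes saturated after adding short arcs, each of which decreases the number of components. By the absence of closed curves, a short arc meets a saturated set in a connected (possibly empty) set.

Let $F$ be saturated, let $w\ge\max\{w(F,r),\delta\}$, and let $h$ be small. By \eqref{e:rest} and the coarea inequality there is $r'\in(r-h,r)$ with
\[
\sum_{y\in\partial B_{r'}\setminus F}q(y)^\alpha\le C_0w^\alpha/h .
\]
Put $\zeta=(h/2C_0)^{1/(1-\alpha)}$ and mark the points of this sum where $q\ge\zeta w$. There are at most $Ch^{-1/(1-\alpha)}=Ch^{3-2n}$ of them, and the sum of $q$ over the other points is at most $w/2$. For each marked point lying on a short arc, add one such arc to $F$, and saturate the result to obtain $F'$.

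Suppose that a short arc contains a point of $B_{r'}\setminus F'$. One of the two subarcs joining this point to $\partial B_s$ avoids $F'$, and hence crosses $\partial B_{r'}\setminus F$ at an unmarked point. Therefore $w(F',r')\le w/2$.

Start from $F=\emptyset$ and $r=s$, and repeat this construction $N\approx|\log\delta|$ times with $h=1/(4N)$. We reach a set $F$ with $w(F,\frac54)\le\delta$. The arcs added by saturation are no more numerous than those added at marked points. So $F$ consists of at most $CN^{2n-2}$ short arcs, and \eqref{e:rest} concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}\label{s:lower}

In this section we construct a Cantor subset of $\Sigma_E$. For $x\in\partial E$ and $r$ small we set
\begin{gather*}
\Psi(x,r)=r^{n-\frac32}\,\theta(x,r)^{\frac25},\\
X(x,r)=\eps^{\frac{2-n}2}r^{\frac32-n}\sup\Big\{\int u\Delta\varphi:\ \varphi\in C_c^\infty(B_{3r/2}(x)),\ |D^2\varphi|\le r^{-2}\Big\}.
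\end{gather*}
If finitely many balls $B_{r_i}(x_i)$, with $x_i\in\partial E$ and $r_i\le20r$, cover $\partial E\cap\overline{B_{3r/2}(x)}$, then
\begin{equation}\label{e:remov}
X(x,r)\lesssim\sum_i(r_i/r)^{n-\frac32}+r^{1/2}.
\end{equation}
This is the removability argument of \cite{Carleson,HP}. By \cite[Lemma 3.1]{HP} there are $\varphi_i\in C_c^\infty(B_{Cr_i}(x_i))$ with $|D^2\varphi_i|\lesssim r_i^{-2}$ whose sum is $1$ on the union of the balls. Proposition \ref{p:holder} gives
\[
\Big|\int u\,\Delta(\varphi\varphi_i)\Big|=\Big|\int(u-u(x_i))\Delta(\varphi\varphi_i)\Big|\lesssim\eps^{\frac{n-2}2}r_i^{n-\frac32},
\]
while $|\Delta u|\le\Lambda$ away from $\partial E$.

Given $\kappa>0$, consider balls $B_r(x)$ with $x\in\partial E$ and $\omega(r)\le\kappa$. We call such a ball \emph{thick} if $\theta(x,r)>\kappa$, and \emph{critical} if
\[
\theta(x,r)<\eps^{n-2}/\kappa\qquad\text{and}\qquad X(x,r)>\kappa .
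\]

\begin{proposition}\label{p:step}
There is a universal $\kappa>0$ with the following property. If $B_r(x)$ is neither thick nor critical, then $\partial E\cap\overline{B_r(x)}$ is covered by finitely many balls $B_{r_i}(x_i)$ centered in this set, with $\kappa r\le r_i\le r/2$ and $\sum\Psi(x_i,r_i)\le\frac12\Psi(x,r)$.
\end{proposition}
\begin{proof}
Otherwise there are normalized counterexamples with $\kappa=\kappa_k\to0$. Then $\theta_k=\mu_k(B_2)\to0$, and $\eps_k\to0$ by Proposition \ref{p:lower}. Consider at most $L/\varrho$ balls of radius comparable to $\varrho$, whose doubles have total $\mu_k$-measure at most $M\theta_k$. By H\"older's inequality,
\begin{equation}\label{e:H2}
\sum\Psi(x_i,r_i)\lesssim\varrho^{\,n-\frac52-\frac25(n-2)}L^{\frac35}(M\theta_k)^{\frac25}\le\varrho^{\frac1{10}}L^{\frac35}(M\theta_k)^{\frac25}.
\end{equation}
Up to a subsequence, one of the following cases occurs. In both we find an admissible cover for large $k$, which is a contradiction.

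\emph{Case 1: $\theta_k/\eps_k^{n-2}\to\infty$.} Apply Proposition \ref{p:limit} and take $F$ and $L$ from Lemma \ref{l:net}. Cover $\partial E_k\cap\overline{B_1}$ by balls centered in this set, with radii
\[
r_i=\tfrac1{16}\min\big\{1,\max\{\dist(x_i,F),\lambda\}\big\},
\]
whose doubles have bounded overlap. There are $O(L/\varrho)$ balls of radius comparable to $\varrho$. Those with $\dist(x_i,F)>\lambda$ have their doubles in the compact set $\overline{B_{9/8}}\setminus N_{\lambda/2}(F)$, whose $\mu_k$-measure is at most $C\delta^\alpha\theta_k$ for large $k$. Summing \eqref{e:H2} over dyadic $\varrho$, we obtain
\[
\sum\Psi(x_i,r_i)\le CL^{\frac35}\big(\delta^{\frac{2\alpha}5}+\lambda^{\frac1{10}}\big)\theta_k^{\frac25}.
\]
Up to a power of $|\log\delta|$, the product $L^{3/5}\delta^{2\alpha/5}$ is of order $\delta^{\alpha-3/5}$, and $\alpha\ge2/3$. It suffices to choose first $\delta$ and then $\lambda$ small.

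\emph{Case 2: $\theta_k/\eps_k^{n-2}\le\Theta<\infty$.} Then $X\to0$. By Proposition \ref{p:holder}, the functions $\eps_k^{(2-n)/2}(u_k-u_k(0))$ converge uniformly to a universally bounded harmonic function in $B_{3/2}$. So there is a universal $C_0$ such that, for each fixed $\varrho\le\frac14$ and large $k$,
\[
\big(\osc_{B_\varrho(y)}u_k\big)^2\le C_0\eps_k^{n-2}\varrho^2\qquad\text{for all }y\in\overline{B_1}.
\]
Let $\delta'$ correspond to $\delta=32^{-n}$ in Proposition \ref{p:nondeg}. Suppose that $y\in\partial E_k\cap\overline{B_1}$ and $\ell(y,\varrho)\le\delta'\eps_k/C_0$. For large $k$, case (ii) of that proposition applies. Hence $\mu_k(B_{\varrho/32}(y))\le32^{-n}\mu_k(B_\varrho(y))$, and so $\ell(y,\varrho/32)\le\ell(y,\varrho)$. We can therefore repeat the argument. After a number of steps depending only on $n$ and $\varrho$, we contradict Proposition \ref{p:lower}.

Thus, for large $k$, $\mu_k(B_\varrho(y))\gtrsim\eps_k^{n-2}\varrho$ for all $y\in\partial E_k\cap\overline{B_1}$. This set is then covered by $C\Theta/\varrho$ balls of radius $\varrho$, and \eqref{e:H2} concludes the proof if $\varrho$ is small.
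\end{proof}

We fix this $\kappa$, which may be taken as small as needed for all the radii below to be small. Starting from a ball $B_\varrho(y)$, apply Proposition \ref{p:step} repeatedly for $N$ generations, never subdividing thick or critical balls. We call the result the \emph{$N$-th refinement} of $B_\varrho(y)$. It is a finite cover of $\partial E\cap B_\varrho(y)$, with centers in $B_{2\varrho}(y)$ and radii in $[\kappa^N\varrho,\varrho]$. Its thick balls, and its \emph{residual} balls (those neither thick nor critical), satisfy
\begin{equation}\label{e:refine}
\sum_{\rm thick}r_i^{n-\frac32}\lesssim\Psi(y,\varrho),\qquad\sum_{\rm residual}r_i^{n-\frac32}\lesssim2^{-N}\eps^{-\frac25(n-2)}\Psi(y,\varrho),
\end{equation}
where we used Proposition \ref{p:lower} in the second estimate.

\begin{lemma}\label{l:first}
Fix $K,Q>0$ and $R>1$. If $\beta$ is large enough, every minimizer has a critical ball.
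\end{lemma}
\begin{proof}
Suppose that this fails along a sequence $\beta\to\infty$. Here constants may depend on $n,K,Q,R$.

\emph{Step 1.} Let $c_R$ be the energy outside $B_R$ of the Coulomb field of a unit charge at the origin. Every sphere $\partial B_s$ with $s>R$ is crossed by the whole flux. So the Cauchy--Schwarz inequality gives $\G(E)\ge c_R+K/|B_1|$.

Conversely, take the uniform charge on $B_1$, with its radial field inside $B_1$ and outside $B_R$. Carry the flux from $\partial B_1$ to $\partial B_R$ by a network $(T,\tau)$ given by Lemma \ref{l:tree}; its cost is $o(1)$. Then
\[
\F(B_1\cup T)\le P(B_1)+Q^2(c_R+K/|B_1|)+o(1).
\]
The volume can be restored at a cost $o(1)$ by \cite[Proposition 3.6]{DHV}. Hence $P(E)\to P(B_1)$. Along a subsequence, $E$ tends to a unit ball and $\mu$ tends to its perimeter measure, which does not charge $\partial B_R$. Therefore
\begin{equation}\label{e:wall}
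\mu(N_h(\partial B_R))\to0\qquad\text{whenever }h=h(\beta)\to0 .
\end{equation}

\emph{Step 2.} Define $r$ by $\omega(2r)=\kappa$, so that $r$ is a fixed multiple of $\eps^{n-2}$. Let $h=Mr$, with $M$ large and fixed. Take radial cut-off functions $\psi$ and $\chi$ which decrease from $1$ to $0$ in $[R-2h,R-h]$ and in $[R+h,R+2h]$ respectively. Then $-\int u\Delta\chi=Q$. In polar coordinates $\Delta\psi$ has zero integral on every ray, so \eqref{e:holder} gives
\[
\Big|\int u\Delta\psi\Big|\le C(\eps^{n-2}/h)^{1/2}\le Q/2
\]
if $M$ is large. Thus $|\int u\Delta(\chi-\psi)|\ge Q/2$.

Split $\chi-\psi$ by a partition of unity into $O(r^{1-n})$ pieces, with supports of diameter at most $r$ and bounded overlap. The pieces whose support misses $\partial E$ contribute $O(r)$ in total. In each of the other supports pick $x_i\in\partial E$. As there are no critical balls, we can apply \eqref{e:remov} and \eqref{e:refine} to the $N$-th refinement of $B_{2r}(x_i)$ and let $N\to\infty$. This gives $X(x_i,r)\lesssim\theta(x_i,2r)^{2/5}+r^{1/2}$. By H\"older's inequality,
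\[
\frac Q2\le C\sum_ir^{n-1}X(x_i,r)+o(1)\le C\mu\big(N_{Ch}(\partial B_R)\big)^{2/5}+o(1),
\]
which contradicts \eqref{e:wall}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We may assume $D>0$. Let $B_r(x)$ be a critical ball and let $\lambda<1/24$. Cover $\partial E\cap\overline{B_{3r/2}(x)}$ by $O(\lambda^{-n})$ balls of radius $\lambda r$ centered in this set, and take their $N$-th refinements.

Since $\theta(x,r)\lesssim\eps^{n-2}$, by \eqref{e:refine} the residual balls satisfy $\sum(r_i/r)^{n-3/2}\le C(n,\lambda)2^{-N}$. Fix $N=N(n,\lambda)$ so that this is much smaller than $\kappa$. All the doubled balls lie in $B_{2r}(x)$, so
\[
\theta(x_i,r_i)\lesssim(\kappa^N\lambda)^{1-n}\eps^{n-2}.
\]
Hence none of the balls is thick if $\beta$ is large in terms of $n$ and $\lambda$. For large $\beta$ we also have $r^{1/2}\ll\kappa$, because $r\le\eps^{n-2}$.

Among the critical balls of the cover, select by Vitali's lemma a subfamily such that the $B_{4r_i}(x_i)$ are disjoint and the $B_{20r_i}(x_i)$ cover all of them. We call its members the \emph{children} of $B_r(x)$. Since $X(x,r)>\kappa$, \eqref{e:remov} shows that the children satisfy $\sum(r_i/r)^{n-3/2}\gtrsim1$. If $\lambda=\lambda(n,D)$ is small enough, we conclude that
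\[
\sum_ir_i^D\ge r^D,\qquad\kappa^N\lambda r\le r_i\le\lambda r,\qquad B_{4r_i}(x_i)\subset B_{7r/4}(x).
\]

Start from the critical ball given by Lemma \ref{l:first}, of radius $r_0$, and iterate. Let $\mathcal C\subset\partial E$ be the resulting Cantor set. Define a probability $\nu$ on $\mathcal C$ by splitting the mass of each ball among its children in proportion to $r_i^D$. A ball of the construction with radius $r$ then receives mass at most $(r/r_0)^D$. Siblings are separated and the ratios of successive radii are bounded below, so $\nu(B_\varrho(y))\le C\varrho^D$ for all $y$ and $\varrho$. Hence $\dim_\Hf\mathcal C\ge D$.

Finally, let $y\in\mathcal C$. There are arbitrarily small critical balls $B_r(x)$ with $B_{r/4}(y)\subset B_{2r}(x)$. Therefore
\[
\liminf_{\varrho\to0}\varrho^{1-n}\mu(B_\varrho(y))\lesssim\eps^{n-2}.
\]
For large $\beta$ this is less than the density of a $C^1$ hypersurface. Thus $\mathcal C\subset\Sigma_E$.
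\end{proof}

\end{document}
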